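\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hm}{{\mathcal H}}
\newcommand{\jac}{{\mathbf J}}
\newcommand{\apmd}{\operatorname{ap}\operatorname{md}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title[Isoperimetry and bounded integral curvature]{An isoperimetric characterization of surfaces of bounded integral curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the converse of the isoperimetric inequality of Alexandrov and Huber. A length surface of locally finite area has bounded integral curvature if and only if the amounts by which disjoint Jordan domains violate the Euclidean isoperimetric inequality have locally bounded sum. If the violation is controlled by a measure, then the same measure bounds the curvature from above. For surfaces, this extends the isoperimetric characterization of upper curvature bounds due to Lytchak and Wenger from multiples of the area to arbitrary Radon measures.
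\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Introduction}

Surfaces of bounded integral curvature were introduced by Alexandrov, see \cite{AZ67}, \cite{Res93}, \cite{Tro22}. Locally, they are the uniform limits of Riemannian surfaces with uniformly bounded total absolute curvature. Such a surface carries a signed curvature measure $\omega=\omega^+-\omega^-$, and every Jordan domain $\Omega$ in it satisfies
\begin{equation}\label{eq:huber}
\ell(\partial\Omega)^2\geq \big(4\pi-2\omega^+(\Omega)\big)\cdot\hm^2(\Omega).
\end{equation}
This is the isoperimetric inequality of Alexandrov \cite{Ale45} and Huber \cite{Hub54}; see also \cite[Section 2.2]{BZ88} and \cite[Section 8.5]{Res93}.

For constant upper curvature bounds, the sharp isoperimetric inequality is known to have a converse. Beckenbach and Rad\'o \cite{BR33} showed that the Euclidean inequality forces a conformal metric to be non-positively curved, and Reshetnyak \cite{Res61} treated non-smooth surfaces. Lytchak and Wenger \cite{LW18b} proved that a proper geodesic space is $\mathrm{CAT}(\kappa)$ if and only if it satisfies the isoperimetric inequality of the model surface of curvature $\kappa$. Properness was removed in \cite{SW23}. Recently, Lytchak and Stadler \cite{LS26} characterized lower curvature bounds on metric surfaces by the areas of balls.

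These results leave open whether \eqref{eq:huber} itself has a converse. Suppose that a metric surface satisfies an inequality of this form with some measure in place of $\omega^+$. Must it have bounded integral curvature? In this paper we show that it must. To our knowledge, this was previously known only for measures bounded by a constant multiple of the area. We do not even need the measure to be given in advance.

\subsection{Main results}

Throughout this introduction, $X$ is a length space which is homeomorphic to a $2$--manifold without boundary and has locally finite Hausdorff measure $\hm^2$. We define the {\it isoperimetric excess} of a Jordan domain $\Omega\subset X$ by
$$\exc(\Omega):=\max\left\{0,\ 4\pi-\frac{\ell(\partial\Omega)^2}{\hm^2(\Omega)}\right\}.$$
For an open set $O\subset X$ we put
$$V(O):=\sup\sum_{i}\exc(\Omega_i),$$
where the supremum is taken over all finite families of pairwise disjoint Jordan domains $\Omega_i$ with closure in $O$. Our main result is the following.

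\begin{thm}\label{thm:main}
The surface $X$ has bounded integral curvature if and only if every point has an open neighborhood $O$ with $V(O)<\infty$. In this case
\begin{equation}\label{eq:comparable}
c\cdot\omega^+(O)\leq V(O)\leq 2\cdot\omega^+(O)
\end{equation}
for every open set $O\subset X$, where $c>0$ is an absolute constant.
\end{thm}

Alexandrov's original definition asks for a bound on the sum of the angle excesses of non-overlapping triangles. Theorem~\ref{thm:main} replaces it by a condition which involves only lengths and areas.

The closures of the domains $\Omega_i$ must be allowed to touch. Indeed, collapse a closed disc in the plane to a point. In the resulting length surface, a Jordan domain can have positive excess only if its closure contains this point. However, small balls around the point have area comparable to their radius, so the surface does not have bounded integral curvature.

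If the excess is dominated by a measure then we obtain a sharp curvature bound.

\begin{thm}\label{thm:measure}
Let $\nu$ be a non-negative Radon measure on $X$ such that
$$\ell(\partial\Omega)^2\geq\big(4\pi-\nu(\Omega)\big)\cdot\hm^2(\Omega)$$
for every Jordan domain $\Omega\subset X$. Then $X$ has bounded integral curvature and $\omega\leq\nu$.
\end{thm}

The unit sphere satisfies the hypothesis with $\nu=\hm^2=\omega$, so the conclusion cannot be improved by a constant factor. For $\nu=\kappa\cdot\hm^2$ with $\kappa\geq0$ the hypothesis is the isoperimetric inequality of the model surface, and we recover the curvature bound of \cite{LW18b} for surfaces. In Theorem~\ref{thm:measure} the measure may be singular and may have a dense set of atoms.

Combining Theorem~\ref{thm:main} with Burago's Theorem~\ref{thm:burago} below gives an isoperimetric criterion for the existence of biLipschitz coordinates.

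\begin{cor}
If every point of $X$ has an open neighborhood $O$ with $V(O)<\infty$ then, outside a discrete set, $X$ is locally biLipschitz homeomorphic to the Euclidean plane.
\end{cor}

The analytic core of the paper is the following extension of the theorem of Beckenbach and Rad\'o, which corresponds to $\nu=0$.

\begin{thm}\label{thm:analytic-intro}
Let $G\subset\C$ be a bounded domain, $\nu$ a finite measure on $G$, and $\lambda\in L^2_{\rm loc}(G)$ a non-negative Borel function which does not vanish almost everywhere. Suppose that
$$\left(\int_{\partial B}\lambda\right)^2\geq\big(4\pi-\nu(B)\big)\int_B\lambda^2$$
for every round disc $B$ with closure in $G$. Then $\log\lambda\in L^1_{\rm loc}(G)$ and $-\Delta\log\lambda\leq\nu$ in the sense of distributions.
\end{thm}

The outline of our proof is that of \cite{LW18b}: we parametrize $X$ conformally, study the conformal factor, and show that it determines the metric. Two steps require new arguments.

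First, mollification does not preserve the hypothesis of Theorem~\ref{thm:analytic-intro}. We use instead a monotonicity formula along discs with moving centers, together with smooth test functions. Test functions are also used in \cite{LS26}, for the opposite curvature bound.

Second, the parametrization may a priori collapse continua, so disjoint discs need not give rise to disjoint Jordan domains in $X$. We overcome this by enclosing the large fibers in curves of small total length.

\section{Preliminaries}

\subsection{Basic notation}

We identify $\R^2$ with $\C$. The open disc of center $z$ and radius $r$ is $B(z,r)$, and $D:=B(0,1)$. For $B=B(z,r)$ we set $\Lambda B:=B(z,\Lambda r)$. The mean value of a function $f$ over a disc or circle $E$ is $\avg_Ef$. The length of a curve $\gamma$ is $\ell(\gamma)$; for a simple curve it equals the measure $\hm^1$ of the image. The measure $\hm^2$ is normalized to be Lebesgue measure on $\C$.

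A {\it Jordan domain} in a surface is the interior of a subset homeomorphic to $\overline D$. It has positive $\hm^2$--measure. A {\it continuum} is a non-empty compact connected set, possibly a point.

\subsection{Surfaces of bounded integral curvature}

Let $G\subset\C$ be a domain and let $\log\lambda$ be the difference of two subharmonic functions on $G$. Let $d_\lambda(z,w)$ be the infimum of $\int_\gamma\lambda$ over the rectifiable curves $\gamma$ in $G$ from $z$ to $w$. The following theorem is due to Reshetnyak, see \cite[Sections 7 and 8]{Res93} and \cite{Tro22}.

\begin{thm}\label{thm:reshetnyak}
Set $\omega:=-\Delta\log\lambda$. If $\omega(\{z\})<2\pi$ for all $z\in G$ then $d_\lambda$ is finite. Whenever $d_\lambda$ is finite, it is a length metric inducing the Euclidean topology, and $(G,d_\lambda)$ has bounded integral curvature, with curvature measure $\omega$ and Hausdorff measure $\lambda^2\,dz$. Every surface of bounded integral curvature is locally isometric to one of this form.
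\end{thm}

We also need a theorem of Burago, see \cite[Section 9]{Res93} and compare \cite{BL03}.

\begin{thm}\label{thm:burago}
Let $x$ be a point of a surface of bounded integral curvature with $\omega(\{x\})<2\pi$, and let $\delta>0$. Then some neighborhood of $x$ is $(1+\delta)$--biLipschitz homeomorphic to a neighborhood of the vertex in the Euclidean cone of total angle $2\pi-\omega(\{x\})$.
\end{thm}

\subsection{Hulls of planar sets}

Let $O$ be a metric space homeomorphic to $\R^2$ with $\hm^2(O)<\infty$. The {\it hull} $\widehat K$ of a compact set $K\subset O$ is the union of $K$ and the relatively compact components of $O\setminus K$. It is compact, its complement is connected, and $\partial\widehat K\subset K$. If $K$ lies in a Jordan domain then so does $\widehat K$.

We use three classical facts from plane topology, see \cite{Kur68} and \cite[Chapter VI]{Why42}.
\begin{enumerate}
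\item[(i)] Every point of $\widehat K$ lies in the hull of a component of $K$.
\item[(ii)] If $K$ is a locally connected continuum then the components of the interior of $\widehat K$ are Jordan domains, and the closures of any two of them share at most one point.
\item[(iii)] (Janiszewski) If $K_1$, $K_2$ are compact and $K_1\cap K_2$ is connected then the hull of $K_1\cup K_2$ is $\widehat K_1\cup\widehat K_2$.
\end{enumerate}
Recall also that a continuum of finite $\hm^1$--measure is locally connected and arcwise connected.

\begin{lem}\label{lem:hull}
Let $K\subset O$ be compact with $\hm^1(K)<\infty$ and $\hm^2(\widehat K)>0$. Then there is a Jordan domain $\Omega\subset\widehat K$ with
$$\frac{\ell(\partial\Omega)^2}{\hm^2(\Omega)}\leq\frac{\hm^1(K)^2}{\hm^2(\widehat K)}.$$
\end{lem}

\begin{proof}
Only countably many components of $K$ are not points. By (i) and (ii), applied to these components, there are Jordan domains $\Omega_j\subset\widehat K$ which cover $\widehat K\setminus K$ and whose boundaries lie in $K$ and pairwise share at most one point. Hence $\sum\ell(\partial\Omega_j)^2\leq\hm^1(K)^2$. Since $\hm^2(K)=0$ we also have $\sum\hm^2(\Omega_j)\geq\hm^2(\widehat K)$. One of the $\Omega_j$ is therefore as required.
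\end{proof}

\subsection{Sobolev parametrizations}

We refer to \cite{HKST15} and \cite{LW17} for Sobolev maps with values in a metric space. A property holds for {\it almost every curve} if the curves for which it fails form a family of $2$--modulus zero. In this case it holds for almost all dilates of a given convex closed curve about an interior point. For given $z,b\in\C$, it also holds for the circle $\partial B(z+r^2b,r)$ for almost every small $r$.

A continuous map $u$ of class $W^{1,2}$ on $D$ has at almost every $z$ an approximate metric derivative $\apmd u_z$, which is a semi-norm on $\R^2$. By \cite[Lemma 3.1]{LW18a} we have
\begin{equation}\label{eq:length}
\ell(u\circ\gamma)=\int\apmd u_{\gamma(t)}(\gamma'(t))\,dt
\end{equation}
for almost every curve $\gamma$, parametrized by arc length, and for all its subcurves. For a norm $s$ let $\jac(s)$ be $\pi$ divided by the Lebesgue measure of the unit ball of $s$, and put $\jac(s):=0$ if $s$ is degenerate. The area formula \cite{Kir94}, \cite{Kar07} provides a null set $N_0$ such that
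$$\int_E\jac(\apmd u_z)\,dz=\int\#\big(u^{-1}(x)\cap E\setminus N_0\big)\,d\hm^2(x)$$
for all Borel sets $E$. The map $u$ is {\it infinitesimally isotropic} if, almost everywhere, $\apmd u_z$ is either zero or a norm for which the largest ellipse in the unit ball is round.

The next proposition collects known results, as in \cite[Section 3]{LS26}; see also \cite{NR23}.

\begin{prop}\label{prop:chart}
Let $X$ be as in the introduction. Every point of $X$ lies in arbitrarily small Jordan domains $O$ which admit a continuous, proper, surjective map $u\colon D\to O$ with connected fibers that is of class $W^{1,2}$ and infinitesimally isotropic.
\end{prop}

\begin{proof}
By \cite[Lemma 5.1]{CR22} the point lies in arbitrarily small Jordan domains $O$ with rectifiable boundary. With its intrinsic metric, $\overline O$ is a geodesic disc with the same lengths and areas \cite[Lemma 2.1]{LW20}. By \cite[Theorems 1.3, 1.4 and 2.3]{MW25}, a geodesic disc of finite area and boundary length admits a continuous map $u_0\colon\overline D\to\overline O$ which minimizes the Reshetnyak energy among the Sobolev discs spanning its boundary. By \cite[Theorem 1.2]{LW20} such a map is a uniform limit of homeomorphisms, so it is surjective and has connected fibers. Since its energy cannot be lowered by a diffeomorphism of $\overline D$, it is infinitesimally isotropic by \cite[Corollary 1.5]{FW20}.

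The sets $u_0^{-1}(O)\subset D$ and $u_0^{-1}(\partial O)\supset\partial D$ are connected. Hence the first is a simply connected domain, and we precompose $u_0$ with a Riemann map onto it.
\end{proof}

Under such a map $u$, preimages of connected sets are connected. If $E\subset D$ and $K\subset O$ are compact then
\begin{equation}\label{eq:hulls}
u(E)\subset K\quad\text{implies}\quad u(\widehat E)\subset\widehat K,
\end{equation}
because $u^{-1}(O\setminus\widehat K)$ is connected, misses $E$, and is not relatively compact in $D$.

\section{The converse of Huber's inequality in the plane}

In this section we prove the following more flexible version of Theorem~\ref{thm:analytic-intro}.

\begin{thm}\label{thm:analytic}
Let $G\subset\C$ be a domain and let $\lambda\in L^2_{\rm loc}(G)$ be a non-negative Borel function which does not vanish almost everywhere. Let $\nu$ be a finite measure with compact support in $\C$ and let $\Lambda\geq1$. Suppose that
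\begin{equation}\label{eq:disc-ineq}
\left(\int_{\partial B}\lambda\right)^2\geq\big(4\pi-\nu(\Lambda B)\big)\int_B\lambda^2
\end{equation}
for almost every circle $\partial B$ with $\overline{2B}\subset G$. Then $\log\lambda\in L^1_{\rm loc}(G)$ and $-\Delta\log\lambda\leq\Lambda^2\nu$.
\end{thm}

Fix $a>\Lambda$ and set
$$U(z):=\frac1{2\pi}\int\log|z-w|\,d\nu(w),\qquad S(z,r):=\avg_{\partial B(z,r)}U.$$
Then $U$ is subharmonic and $\Delta U=\nu$. The function $S$ is continuous and decreases to $U(z)$ as $r\searrow0$. It is locally Lipschitz in $r$, and $2\pi r\,\partial_rS(z,r)=\nu(B(z,r))$ for almost every $r$.

\begin{lem}\label{lem:monotone}
Let $z\in G$, $b\in\C$ and $B_r:=B(z+r^2b,r)$. Then the function
$$r\mapsto\exp\big(S(z,ar)+2r^2|b|^2+4r^4|b|^4\big)\cdot\avg_{B_r}\lambda^2$$
is non-decreasing as long as $\overline{2B_r}\subset G$ and $r|b|<\min\{\frac12,a-\Lambda\}$.
\end{lem}

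\begin{proof}
The function $\Phi(r):=\int_{B_r}\lambda^2$ is absolutely continuous, and
$$\Phi'(r)=\int_{\partial B_r}\lambda^2\cdot(1+2r\langle b,n\rangle)$$
for almost every $r$, where $n$ is the outer unit normal. The Cauchy--Schwarz inequality gives
$$\left(\int_{\partial B_r}\lambda\right)^2\leq\Phi'(r)\int_{\partial B_r}\frac{1}{1+2r\langle b,n\rangle}=\frac{2\pi r\,\Phi'(r)}{\sqrt{1-4r^2|b|^2}}.$$
We have $\Lambda B_r\subset B(z,ar)$, and $2\sqrt{1-x}\geq2-x-x^2$ for $x\in[0,1]$. Thus \eqref{eq:disc-ineq} yields
$$r\,\Phi'(r)\geq\left(2-\frac{\nu(B(z,ar))}{2\pi}-4r^2|b|^2-16r^4|b|^4\right)\Phi(r)$$
for almost every $r$. This is the assertion.
\end{proof}

\begin{lem}\label{lem:exp}
Let $r>0$ and $0<t\leq1$. Let $\sigma$ be a measure on $B(0,4r)$ of mass at most $t$, let $Y$ be a measurable function on $B(0,2r)$ with $|Y|\leq t$, and set
$$Z(y):=Y(y)+\int\log\frac{6r}{|y-w|}\,d\sigma(w).$$
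Then every disc $B\subset B(0,2r)$ of radius at least $r$ satisfies
$$\avg_Be^{|Z|/t}\leq24e\quad\text{and}\quad\avg_B(e^Z-1-Z)\leq24e\cdot t^2.$$
\end{lem}

\begin{proof}
The logarithm is non-negative, and the mean of $6r/|y-w|$ over $y\in B(0,2r)$ is at most $6$ for every $w$. The first estimate follows from Jensen's inequality for the normalized measure $\sigma$; it is trivial if $\sigma=0$. The second follows from the first, because comparing power series gives $e^Z-1-Z\leq t^2e^{|Z|/t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
By Lemma~\ref{lem:monotone} with $b=0$, the continuous functions $z\mapsto e^{S(z,ar)}\avg_{B(z,r)}\lambda^2$ decrease as $r\searrow0$. Hence
$$f(z):=e^{(2a^2-1)U(z)}\cdot\lim_{r\searrow0}e^{S(z,ar)}\avg_{B(z,r)}\lambda^2$$
defines an upper semi-continuous function $f\colon G\to[0,\infty)$. It equals $\lambda^2e^{2a^2U}$ almost everywhere. We will show that $\log f$ is subharmonic. Since $f\not\equiv0$, this gives $\log\lambda\in L^1_{\rm loc}(G)$ and $-\Delta\log\lambda\leq a^2\nu$. The theorem then follows by letting $a\searrow\Lambda$.

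Suppose that $\log f$ is not subharmonic. Then on some disc it exceeds a harmonic polynomial which dominates it on the boundary. After subtracting a small multiple of $|z|^2$ from this polynomial and adding a constant, we obtain a smooth function $h$ with $\Delta h<0$ which touches $\log f$ from above at an interior point. We may assume that this point is $0$.

Since $f(0)>0$ we have $U(0)>-\infty$, and so $\nu(\{0\})=0$. The function $\varphi:=h-2a^2U$ satisfies $\lambda^2\leq e^\varphi$ almost everywhere near $0$, and $\avg_{B(0,r)}\lambda^2\to e^{\varphi(0)}$. For $b\in\C$ the disc $B_r=B(r^2b,r)$ lies between the discs $B(0,r\pm r^2|b|)$, so $\avg_{B_r}\lambda^2$ has the same limit. With $N(r):=S(0,r)-U(0)\geq0$, Lemma~\ref{lem:monotone} therefore implies
\begin{equation}\label{eq:touch}
0\leq N(ar)+2r^2|b|^2+4r^4|b|^4+\log\avg_{B_r}e^{\varphi-\varphi(0)}
\end{equation}
for all small $r$. From now on we use only this inequality and $\Delta h(0)<0$.

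The potential of the part of $\nu$ outside a small disc around $0$ is harmonic near $0$. We can absorb it into $h$ without changing $\varphi$, $\Delta h$ or $N$ near $0$. Thus we may assume that the total mass $m$ of $\nu$ is as small as we wish in terms of $a$. Below, $C$ denotes constants depending only on $a$. Constants denoted $C'$ may depend on all the data, but not on $r$ or $\rho$.

Set
$$M(r):=\avg_{B(0,r)}U-U(0)=\frac1{2\pi}\int_{B(0,r)}\left(\log\frac r{|w|}-\frac12+\frac{|w|^2}{2r^2}\right)d\nu(w).$$
The integrand is non-negative, and it is at least $\frac14$ for $|w|\leq r/2$. Hence
\begin{equation}\label{eq:mass-M}
0\leq\nu(B(0,r))\leq8\pi M(2r).
\end{equation}
Put $E(r):=2a^2M(r)-N(ar)$ and fix a small $r_0>0$. From $(r^2M)'=2rN$ we get $(r^{-2}M)'=-2r^{-3}(2M-N)$. Moreover, since $N\geq 0$,
$$\int_\rho^{r_0}\frac{N(ar)}{r^3}\,dr=a^2\int_{a\rho}^{ar_0}\frac{N(r)}{r^3}\,dr\leq a^2\int_\rho^{r_0}\frac{N(r)}{r^3}\,dr+C'.$$
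It follows that
\begin{equation}\label{eq:ode}
\frac{M(\rho)}{\rho^2}\leq C'+\frac2{a^2}\int_\rho^{r_0}\frac{E(r)}{r^3}\,dr\qquad\text{for }0<\rho\leq r_0.
\end{equation}

We first claim that
\begin{equation}\label{eq:decay}
\nu(B(0,r))\leq C'r^{3/2}.
\end{equation}
To see this, let
$$P(r):=\int\min\{1,r/|w|\}\,d\nu(w)=r\int_r^\infty\frac{\nu(B(0,s))}{s^2}\,ds$$
and note that $P\leq m$. Let $\sigma_r$ be the restriction of $\frac{a^2}\pi\nu$ to $B(0,4r)$ and set
$$\varphi_r(y):=h(y)-\frac{a^2}\pi\int_{|w|\geq4r}\log|y-w|\,d\nu(w).$$
Up to an additive constant, $\varphi$ is the function $Z$ of Lemma~\ref{lem:exp} with $\sigma=\sigma_r$ and $Y=\varphi_r-\varphi_r(0)$. We may take $t=C'r+CP(r)$, which is at most $1$ if $m$ and $r_0$ are small. Using $\log x\leq x-1$ we obtain
$$\log\avg_{B(0,r)}e^{\varphi}\leq\avg_{B(0,r)}\varphi+C'r^2+CP(r)^2.$$
Furthermore,
\begin{equation}\label{eq:mean-phi}
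\avg_{B(0,r)}\varphi-\varphi(0)=\tfrac18\Delta h(0)\,r^2-2a^2M(r)+O(r^3).
\end{equation}
Thus \eqref{eq:touch} with $b=0$ gives
\begin{equation}\label{eq:E-bound}
E(r)\leq C'r^2+CP(r)^2\qquad\text{for }0<r\leq r_0.
\end{equation}

The number $Q(\rho):=\sup_{r\geq\rho}r^{-3/4}M(r)$ is finite because $M$ grows at most logarithmically. By \eqref{eq:mass-M} we have $P(r)\leq CQ(\rho)r^{3/4}$ for $r\geq\rho$. Hence $P(r)^2\leq CmQ(\rho)r^{3/4}$ for these $r$. We insert this into \eqref{eq:E-bound} and apply \eqref{eq:ode} at each radius in $[\rho,r_0]$ to get
$$Q(\rho)\leq C'+CmQ(\rho).$$
If $Cm\leq\frac12$ then $Q$ is bounded, and so $P(r)\leq C'r^{3/4}$. Now \eqref{eq:E-bound} gives $E(r)\leq C'r^{3/2}$, and \eqref{eq:ode} gives $M(r)\leq C'r^{3/2}$. By \eqref{eq:mass-M} this proves the claim.

By \eqref{eq:decay} the vector
$$g:=\nabla h(0)+\frac{a^2}\pi\int\frac w{|w|^2}\,d\nu(w)$$
is well defined, and on $B(0,2r)$ we have
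$$|\nabla\varphi_r-g|\leq C'r+C\int_{|w|<4r}\frac{d\nu}{|w|}+Cr\int_{|w|\geq4r}\frac{d\nu}{|w|^2}\leq C'r^{1/2}.$$
Hence $\varphi(y)=\langle g,y\rangle+Z(y)$ up to an additive constant, where $Z$ is now as in Lemma~\ref{lem:exp} with $t=C'r^{3/2}$.

Let $b\in\C$ and $B_r=B(r^2b,r)$. On $B_r$ the function $\xi(y):=\langle g,y-r^2b\rangle$ is of size $O(r)$, has mean zero, and has mean square $\frac14|g|^2r^2$. By Lemma~\ref{lem:exp},
$$\avg_{B_r}e^{\xi+Z}\leq\avg_{B_r}e^\xi(1+Z)+O(r^3)=1+\tfrac18|g|^2r^2+\avg_{B_r}Z+O(r^{5/2}).$$
The symmetric difference of $B_r$ and $B(0,r)$ has area $O(r^3)$, and the mean of $Z^4$ over $B(0,2r)$ is $O(r^6)$. By H\"older's inequality, the means of $Z$ over these two discs differ by $O(r^{9/4})$. Consequently,
$$\log\avg_{B_r}e^\varphi\leq\avg_{B(0,r)}\varphi+r^2\langle g,b\rangle+\tfrac18|g|^2r^2+O(r^{9/4}).$$
Together with \eqref{eq:touch} and \eqref{eq:mean-phi} this yields
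$$E(r)\leq\tfrac18\Delta h(0)\,r^2+2\,\big|b+\tfrac14g\big|^2r^2+O(r^{9/4}).$$
We choose $b=-g/4$. Since $\Delta h(0)<0$, the right-hand side of \eqref{eq:ode} tends to $-\infty$ as $\rho\searrow0$. This contradicts $M\geq0$.
\end{proof}

\section{From Jordan domains to round discs}\label{sec:transfer}

Let $X$ be as in the introduction and suppose that $x_0\in X$ has a neighborhood on which $V$ is finite. For $\delta>0$ we call a point {\it $\delta$--regular} if all Jordan domains in some neighborhood of it have excess at most $\delta$. In an open set on which $V$ is finite, only finitely many points fail to be $\delta$--regular.

Let $\delta_0\in(0,\pi]$ be the absolute constant fixed after Lemma~\ref{lem:isometry}. Choose $u\colon D\to O$ as in Proposition~\ref{prop:chart}, with $O\ni x_0$ so small that $V(O)<\infty$ and all points of $O\setminus\{x_0\}$ are $\delta_0$--regular. We set
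$$F:=u^{-1}(x_0)\quad\text{and}\quad G:=D\setminus F.$$
Then $F$ is a continuum and $G$ is a domain. By Lemma~\ref{lem:hull}, every $\delta$--regular point of $O$ lies in a Jordan domain $W$ with closure in $O$ such that
\begin{equation}\label{eq:regular}
(4\pi-\delta)\cdot\hm^2(\widehat K)\leq\hm^1(K)^2\qquad\text{for all compact }K\subset W.
\end{equation}
In this section we show that $u$ is weakly conformal and that Theorem~\ref{thm:analytic} applies to its conformal factor on $G$.

\subsection{Conformality}

The exclusion of non-Euclidean norms in the next proof follows \cite{LW18b}.

\begin{lem}\label{lem:conformal}
There is a non-negative Borel function $\lambda\in L^2(D)$ such that $\apmd u_z=\lambda(z)|\cdot|$ almost everywhere and such that $\lambda$ vanishes on every fiber of $u$ which is not a point. Moreover, for every Borel set $E\subset D$,
\begin{equation}\label{eq:area}
\int_E\lambda^2\leq\hm^2(u(E)).
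\end{equation}
\end{lem}

\begin{proof}
We view $z\mapsto\apmd u_z$ as an $L^2$--map with values in the space of continuous functions on the unit circle. Let $z$ be an $L^2$--Lebesgue point of this map which is also a Lebesgue point of the jacobian, and suppose that $s:=\apmd u_z$ is a norm.

The continuous functions $w\mapsto r^{-1}d(u(z+rw),u(z))$ on $D$ have bounded Dirichlet integrals and converge to $s$ in measure as $r\to0$. By Fubini's theorem and Fatou's lemma, some sequence of them is bounded in $W^{1,2}$ on a fixed circle around $0$ and converges there almost everywhere, hence uniformly. Since $s>0$ on this circle, the fiber through $z$ misses arbitrarily small circles around $z$. Being connected, it equals $\{z\}$. The area formula now gives
$$\int_E\jac(\apmd u_z)\,dz\leq\hm^2(u(E))$$
for all Borel sets $E$.

In particular, the jacobian vanishes almost everywhere on the preimage of a countable set. So for almost every $z$ as above, $u(z)$ is $\delta$--regular for all $\delta>0$. Suppose that the norm $s$ at such a point is not Euclidean. Let $I$ be the polar of the unit ball of $s$, rotated by a right angle. The $s$--length $L$ of $\partial I$ is twice the Lebesgue measure $|I|$. The Blaschke--Santal\'o inequality and its equality case therefore give $L^2<(4\pi-\delta)\jac(s)|I|$ for some $\delta>0$, see \cite{Tho96}.

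By \eqref{eq:length} and the choice of $z$, there are radii $r\to0$ for which $K:=u(z+r\,\partial I)$ satisfies $\hm^1(K)\leq r(L+o(1))$. By \eqref{eq:hulls} we also have $\hm^2(\widehat K)\geq r^2(\jac(s)|I|-o(1))$. This contradicts \eqref{eq:regular}.

Since $u$ is infinitesimally isotropic, we conclude that $\apmd u_z=\lambda(z)|\cdot|$ almost everywhere, and \eqref{eq:area} follows. The union of the fibers which are not points is an $F_\sigma$--set. By the second paragraph $\lambda$ vanishes almost everywhere on it, and we redefine $\lambda$ to be zero there.
\end{proof}

Since $u$ is not constant on $G$, the function $\lambda$ does not vanish almost everywhere on $G$.

\subsection{Enclosing a continuum by short curves}

Let $\Gamma\subset D$ be a continuum with connected complement which is not a point. Let $\psi$ be a conformal map from the cylinder $(\R/2\pi\Z)\times(0,\infty)$ onto $\C\setminus\Gamma$, so that the lower end corresponds to $\Gamma$. For $w\in\R/2\pi\Z$ and small $r$, let $H(w,r)$ and $c(w,r)$ be the images under $\psi$ of the open half-disc and the open half-circle with center $(w,0)$ and radius $r$. Put
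$$A(w,r):=\int_{H(w,r)}\lambda^2\quad\text{and}\quad L(w,r):=\ell(u\circ c(w,r)).$$
We apply \eqref{eq:length} to $u\circ\psi$ and use the Cauchy--Schwarz inequality. This shows that, for every $w$ and almost every small $r$,
\begin{equation}\label{eq:half-disc}
L(w,r)^2\leq\pi r\,\partial_rA(w,r)<\infty.
\end{equation}

\begin{lem}\label{lem:enclose}
Let $W$ satisfy \eqref{eq:regular} with $\delta=\pi$. Let $T\subset W$ be a continuum with $\hm^1(T)<\infty$ and let $\eta>0$. Then there is an open set $N\supset u^{-1}(T)$ with compact closure in $u^{-1}(W)$ such that
$$\hm^1(u(\partial N))\leq60\,\hm^1(T)+\eta.$$
\end{lem}

\begin{proof}
The set $\Gamma:=u^{-1}(\widehat T)$ is a continuum in $u^{-1}(W)$ with connected complement. If it is a point then the Courant--Lebesgue lemma allows us to take a small disc for $N$. Otherwise we use the notation above.

Fix $w$ and a small $r$ for which \eqref{eq:half-disc} holds, and write $c$, $H$, $L$, $A$ for short. The curve $u\circ c$ has finite length, so it has two endpoints. They lie in $\partial\widehat T\subset T$. Let $\alpha$ be a shortest arc in $T$ between them, possibly a point, and let $\tau=\tau(w,r)$ be its length.

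Both ends of $c$ accumulate only on the continuum $u^{-1}(\alpha)\subset\Gamma$. The compact set $c\cup u^{-1}(\alpha)$ separates the two sides of $c$. Indeed, otherwise some closed curve would avoid $u^{-1}(\alpha)$ and cross $c$ exactly once, and its winding number would not be constant on $u^{-1}(\alpha)$. The side opposite to $H$ is joined to infinity in $\C\setminus(\Gamma\cup c)$. Hence $H$ lies in the hull of $c\cup u^{-1}(\alpha)$, and \eqref{eq:hulls}, \eqref{eq:regular} and \eqref{eq:area} give
$$3\pi A\leq(L+\tau)^2.$$

We claim that for every $w$ there are arbitrarily small such $r$ with
\begin{equation}\label{eq:good-radius}
L(w,r)\leq10\,\tau(w,r)+\frac{\eta r}{2\pi}.
\end{equation}
If not, then $\tau\leq L/10$ and $L\geq\eta r/(2\pi)$ for almost all small $r$. By \eqref{eq:half-disc}, the first inequality gives $3A\leq1.21\,r\,\partial_rA$ and hence $A=o(r^2)$. The second gives $A\geq\eta^2r^2/(8\pi^3)$. This contradiction proves the claim.

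Choose a minimal finite cover of $\R/2\pi\Z$ by short intervals $(w_j-r_j,w_j+r_j)$ which satisfy \eqref{eq:good-radius}. No point lies in three of them, so $\sum r_j\leq2\pi$. Moreover, the intervals can be divided into three families, each consisting of disjoint intervals. The set $N:=\Gamma\cup\bigcup H(w_j,r_j)$ is open and its boundary lies in the union of the curves $c_j:=c(w_j,r_j)$. If the radii are small then $N$ has compact closure in $u^{-1}(W)$. It remains to show that $\sum\tau(w_j,r_j)\leq2\hm^1(T)$ for each of the three families.

Fix a family, and let $T'\subset T$ be a finite topological tree containing the endpoints of its curves $u\circ c_j$. We count these endpoints among the vertices. The number $\tau(w_j,r_j)$ is at most the length of the arc of $T'$ between the endpoints of $u\circ c_j$. So it suffices to show that no edge of $T'$ belongs to three of these arcs.

Suppose that an edge belongs to the arcs for $c_1$, $c_2$, $c_3$. Removing its interior leaves two disjoint subtrees, whose preimages are disjoint continua $\Gamma_1,\Gamma_2\subset\Gamma$. Each of $c_1$, $c_2$, $c_3$ has one end accumulating only on $\Gamma_1$ and the other only on $\Gamma_2$. The vertical rays in the cylinder join the three midpoints of these curves to $\infty$. The rays are disjoint and meet the curves nowhere else. After replacing $\Gamma_1$ and $\Gamma_2$ by small connected open neighborhoods, we find a graph in the sphere which has $K_{3,3}$ as a minor. Its vertex classes are $\{\Gamma_1,\Gamma_2,\infty\}$ and the three midpoints. This is impossible.
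\end{proof}

\subsection{The excess of round discs}

We call a disc $B$ {\it admissible} if $\overline{2B}\subset G$, $\int_B\lambda^2>0$, and $\ell(u\circ\alpha)=\int_\alpha\lambda<\infty$ for all arcs $\alpha\subset\partial B$. The last condition holds for almost every circle. For an admissible disc we set
$$e(B):=\max\left\{0,\ 4\pi-\Big(\int_{\partial B}\lambda\Big)^2\Big/\int_B\lambda^2\right\}.$$

\begin{prop}\label{prop:transfer}
If $B_1,\dots,B_n$ are admissible and the discs $2B_i$ are pairwise disjoint then $\sum e(B_i)\leq V(O)$.
\end{prop}

\begin{proof}
It is enough to find, for an admissible disc $B$, Jordan domains $\Omega$ with closure in $O$ such that $u^{-1}(\Omega)\subset2B$ and $\exc(\Omega)\geq e(B)-o(1)$.

The set $R:=u(D\setminus2B)$ is connected, closed in $O$, and not compact. The compact set $\Sigma:=\partial B\cap u^{-1}(R)$ consists of points with non-trivial fibers, so $\lambda=0$ on $\Sigma$. Given $\eta>0$, we can thus cover $\Sigma$ by closed arcs $\alpha_1,\dots,\alpha_k\subset\partial B$ with $\sum\int_{\alpha_i}\lambda<\eta$.

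All points of the compact set $u(\partial B)$ are $\pi$--regular. Hence, if $\eta$ is small, each continuum $T_i:=u(\alpha_i)$ lies in a Jordan domain $W_i$ satisfying \eqref{eq:regular} with $\delta=\pi$. Lemma~\ref{lem:enclose} provides open sets $N_i\supset u^{-1}(T_i)$ with compact closure in $u^{-1}(W_i)$ such that
$$\sum\hm^1(u(\partial N_i))\leq61\eta.$$
Since $\overline{N_i}$ lies in the hull of $\partial N_i$, it follows from \eqref{eq:hulls}, \eqref{eq:regular} and \eqref{eq:area} that $\sum\int_{\overline{N_i}}\lambda^2\leq(61\eta)^2$. Set $B':=B\setminus\bigcup\overline{N_i}$ and $K:=u(\partial B')$. Then
$$\hm^1(K)\leq\int_{\partial B}\lambda+61\eta\quad\text{and}\quad\hm^2(\widehat K)\geq\int_{B'}\lambda^2\geq\int_B\lambda^2-(61\eta)^2.$$

A fiber which meets both $\overline B$ and $D\setminus2B$ contains a point of $\Sigma$. It is therefore contained in some $N_i$ and misses $\partial B'$. Thus $K$ is disjoint from $R$. Since $R$ is connected and not relatively compact, $\widehat K$ is also disjoint from $R$. This means that $u^{-1}(\widehat K)\subset2B$. We now apply Lemma~\ref{lem:hull} to $K$ and let $\eta\to0$.
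\end{proof}

\begin{lem}\label{lem:measure}
There is a compactly supported measure $\nu$ on $\C$ of mass at most $4V(O)$ such that $e(B)\leq\nu(40B)$ for every admissible disc $B$.
\end{lem}

\begin{proof}
By the standard one-third trick there are four systems of dyadic squares with the following property. Every square parallel to the axes lies in a square from one of the systems whose side is at most six times as long. Thus, if $B$ has radius $r$ then $2B$ lies in a dyadic square $Q$ of side at most $24r$, and $\overline Q\subset40B$.

Fix one system and consider its squares of side at most $16$ which meet $D$. Let $\mu(Q)$ be the supremum of $\sum e(B_i)$ over the finite families of admissible discs for which the $2B_i$ are disjoint and contained in $Q$. Then
$$\mu'(Q):=\mu(Q)-\sum_{Q'}\mu(Q')\geq0,$$
where $Q'$ runs through the children of $Q$.

Define a measure $\nu_k$ as follows. Place the mass $\mu(Q)$ at the center of each square of side $2^{-k}$, and the mass $\mu'(Q)$ at the center of each larger square. The total mass is the sum of $\mu$ over the squares of side $16$, which is at most $V(O)$ by Proposition~\ref{prop:transfer}. Moreover, $\nu_k(\overline Q)\geq\mu(Q)$ whenever $Q$ has side at least $2^{-k}$. A weak limit of a subsequence therefore gives mass at least $\mu(Q)$ to every $\overline Q$. The sum $\nu$ of these limits over the four systems is as required.
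\end{proof}

Thus \eqref{eq:disc-ineq} holds on $G$ with $\Lambda=40$. Let $U$ be the potential of $\nu$; it is bounded from above on $D$. By Theorem~\ref{thm:analytic},
\begin{equation}\label{eq:subharmonic}
\log\lambda+1600\,U\ \text{ agrees almost everywhere with a subharmonic function on }G.
\end{equation}
From now on $\lambda$ denotes the corresponding representative, and $\omega:=-\Delta\log\lambda\leq1600\,\nu$ on $G$.

\section{Identification of the metric and proofs of the main results}

We keep the setting of Section~\ref{sec:transfer} and show that $u$ is a local isometry with respect to $d_\lambda$. As in \cite{LW18b}, we detect shortcuts by inserting them into a round circle.

\begin{lem}\label{lem:isometry}
For every $\eta>0$ there is $\delta(\eta)\in(0,1)$, depending only on $\eta$, with the following property. If $z\in G$ satisfies $\omega(\{z\})=0$ and $u(z)$ is $\delta(\eta)$--regular, then $u$ is $(1+\eta)$--biLipschitz with respect to $d_\lambda$ on a neighborhood of $z$.
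\end{lem}

The constant used in Section~\ref{sec:transfer} is $\delta_0:=\delta(1)$.

\begin{proof}
Let $\delta>0$ and suppose that $u(z)$ is $\delta$--regular. By Theorems~\ref{thm:reshetnyak} and \ref{thm:burago} there is a homeomorphism $\chi$ from a neighborhood of $z$ onto a round disc which is $(1+\delta)$--biLipschitz with respect to $d_\lambda$.

As a map between Euclidean domains, $\chi$ has the upper gradient $(1+\delta)\lambda\in L^2$. Its volume derivative is at least $(1+\delta)^{-2}\lambda^2$. So $\chi$ is quasiconformal, and $\lambda\,\|(D\chi)^{-1}\|\leq(1+\delta)^3$ almost everywhere. Hence the continuous Sobolev map $v:=u\circ\chi^{-1}$ is $(1+\delta)^3$--Lipschitz. By \eqref{eq:area} it satisfies $\hm^2(v(E))\geq(1+\delta)^{-2}|E|$ for Borel sets $E$.

Fix a small angle $\theta>0$. Let $p\neq q$ be close to $\chi(z)$ and define $\rho$ by $|p-q|=2\rho\sin\theta$. Let $c_1$ and $c_2$ be the two circular arcs from $p$ to $q$ of radius $\rho$ and length $2\rho(\pi-\theta)$. They bound a Jordan domain $J$ of area $2\rho^2\beta$, where $\beta:=\pi-\theta+\sin\theta\cos\theta$. Let $\gamma$ be a geodesic from $v(p)$ to $v(q)$, possibly constant.

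The compact sets $u^{-1}(\gamma)\cup\chi^{-1}(c_i)$, $i=1,2$, intersect in the continuum $u^{-1}(\gamma)$. By Janiszewski's theorem their hulls cover $\chi^{-1}(J)$. It follows from \eqref{eq:hulls} that one of the sets $K_i:=\gamma\cup v(c_i)$ satisfies $\hm^2(\widehat K_i)\geq(1+\delta)^{-2}\rho^2\beta$. If $p$ and $q$ are close enough to $\chi(z)$ then \eqref{eq:regular} applies to $K_i$ and gives
$$\frac{d(v(p),v(q))}{|p-q|}\geq\frac{(1+\delta)^{-1}\sqrt{(4\pi-\delta)\beta}-2(1+\delta)^3(\pi-\theta)}{2\sin\theta}.$$
Since $\beta=\pi+O(\theta^3)$, the right-hand side equals $1+O(\theta^2)$ for $\delta=0$. The lemma follows by choosing first $\theta$ and then $\delta$ sufficiently small.
\end{proof}

\begin{prop}\label{prop:homeo}
The map $u\colon D\to O$ is a homeomorphism, and $\log\lambda$ is the difference of two subharmonic functions on $D$.
\end{prop}

\begin{proof}
A non-trivial fiber in $G$ is uncountable, so it would contain a point which is not an atom of $\omega$. By Lemma~\ref{lem:isometry} the map $u$ is injective near such a point, which is impossible since the fiber is connected. Thus $u$ is injective on $G$.

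Suppose that $F$ is not a point, and use the notation preceding Lemma~\ref{lem:enclose} with $\Gamma=F$. The set $u(H(w,r))$ is a Jordan domain bounded by $u(c(w,r))\cup\{x_0\}$. Disjoint half-discs give disjoint Jordan domains. Since $V(O)<\infty$, only finitely many points of $\R/2\pi\Z$ are limits of shrinking half-discs whose images have excess greater than $\pi$. Hence there are an open interval $I$ and $r_0>0$ such that, by \eqref{eq:area} and \eqref{eq:half-disc},
$$3\pi A(w,r)\leq L(w,r)^2\leq\pi r\,\partial_rA(w,r)$$
for all $w\in I$ and almost all $r<r_0$. Therefore $A(w,r)\leq Cr^3$ with $C$ independent of $w\in I$.

By \eqref{eq:subharmonic} the function $f:=\lambda e^{1600U}$ is log-subharmonic on $G$. Thus $\tilde f:=(f\circ\psi)|\psi'|$ is log-subharmonic near the lower end of the cylinder. As $U$ is bounded from above, the mean value inequality for $\tilde f^2$ gives
$$\tilde f(w,t)^2\leq Ct^{-2}A(w,2t)\leq Ct\qquad\text{for $w\in I$ and small $t$.}$$
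So $\log\tilde f$ remains subharmonic when it is extended by $-\infty$ across $I$. It is then identically $-\infty$, contradicting the local integrability of $\log\lambda$ on $G$. Hence $F$ is a point $z_0$, and the proper continuous bijection $u$ is a homeomorphism.

Finally, since $f\in L^2(D)$, the mean value inequality shows that $|z-z_0|f(z)$ is bounded near $z_0$. Its logarithm therefore extends to a subharmonic function on $D$. This proves the second assertion.
\end{proof}

We now regard $\omega=-\Delta\log\lambda$ as a signed Radon measure on $D$. By the preceding proof, $\omega^+$ is finite.

\begin{prop}\label{prop:isometry}
The distance $d_\lambda$ on $D$ is finite and $u\colon(D,d_\lambda)\to O$ is a local isometry.
\end{prop}

\begin{proof}
Let $D'$ be obtained from $D$ by removing the finitely many points with $\omega(\{z\})\geq2\pi$. Theorem~\ref{thm:reshetnyak} applies to $D'$. The measure $\omega$ has countably many atoms, and all but countably many points of $O$ are $\delta$--regular for every $\delta$. So by Lemma~\ref{lem:isometry} there is a countable set outside of which $u$ is locally $(1+\eta)$--biLipschitz for every $\eta>0$. Thus $u$ preserves $\hm^1$ on $(D',d_\lambda)$, and hence the lengths of arcs.

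We next show that each removed point is at finite distance. After a translation we may assume that the point is $0$. Near $0$, the function $\log\lambda$ differs by a bounded function from $-\frac1{2\pi}\int_{B_0}\log|z-w|\,d\omega(w)$, where $B_0$ is a small disc around $0$. For large $k$ put $r=2^{-k}$ and
$$R_k:=\{r\leq|z|\leq2r\},\qquad R_k':=\{r/2<|w|<4r\}.$$
If $w\notin R_k'$ then the oscillation of $\log|z-w|$ over $z\in R_k$ is at most $\log5$. Hence there are numbers $\lambda_k>0$ and a constant $C$ independent of $k$ such that on $R_k$
$$C^{-1}\lambda_ke^{-p_k^-}\leq\lambda\leq C\lambda_ke^{p_k^+},\qquad p_k^\pm(z):=\frac1{2\pi}\int_{R_k'}\log\frac{6r}{|z-w|}\,d\omega^\pm(w).$$
For large $k$ we have $|\omega|(R_k')\leq2\pi$, and Jensen's inequality gives $\int_{R_k}\lambda\leq C\lambda_kr^2$.

On the other hand, $p_k^-(z)\leq q_k(|z|)$, where
$$q_k(t):=\frac1{2\pi}\int_{R_k'}\log\frac{6r}{|t-|w||}\,d\omega^-(w).$$
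The mean of $q_k$ over $[r,2r]$ is bounded independently of $k$. By Jensen's inequality again, the $d_\lambda$--distance between the two boundary circles of $R_k$ is at least
$$C^{-1}\lambda_k\int_r^{2r}e^{-q_k(t)}\,dt\geq c\,\lambda_kr,$$
with $c>0$ independent of $k$.

Since $X$ is a length space, there is a short rectifiable arc ending at $u(0)$. Its preimage, with $0$ removed, has finite length in $(D',d_\lambda)$ and crosses $R_k$ for all large $k$. Therefore $\sum\lambda_k2^{-k}<\infty$. It follows that $\lambda(z)/|z|$ is integrable near $0$, so $\lambda$ is integrable along almost every short segment ending at $0$.

Thus $d_\lambda$ is finite on $D$, and Theorem~\ref{thm:reshetnyak} applies to all of $D$. The argument of the first paragraph now shows that the homeomorphism $u$ preserves the lengths of all arcs. Since $(D,d_\lambda)$ and $X$ are length spaces, $u$ is a local isometry.
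\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $X$ has bounded integral curvature then \eqref{eq:huber} gives $\exc(\Omega)\leq2\omega^+(\Omega)$. Hence $V(O)\leq2\omega^+(O)$ for all open sets $O$, and this is finite when $O$ is relatively compact. Conversely, suppose that $V$ is finite near every point. Then Proposition~\ref{prop:isometry} and Theorem~\ref{thm:reshetnyak} show that $X$ has bounded integral curvature.

It remains to prove the first inequality in \eqref{eq:comparable}. Consider a homeomorphism $u\colon(D,d_\lambda)\to O'\subset O$ which is a local isometry. It maps each round disc $B$ with $\overline B\subset D$ to a Jordan domain of area $\int_B\lambda^2$ and boundary length at most $\int_{\partial B}\lambda$. So the conclusion of Proposition~\ref{prop:transfer} holds for all discs with $\overline{2B}\subset D$, with $V(O')$ on the right-hand side. The proof of Lemma~\ref{lem:measure} and Theorem~\ref{thm:analytic} then give
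$$\omega^+(O')\leq4\cdot40^2\cdot V(O').$$
By the Besicovitch covering theorem, applied in isothermal charts, $O$ is covered up to an $\omega^+$--null set by countably many disjoint sets $O'$ of this kind. The sum of the numbers $V(O')$ is at most $V(O)$. Thus \eqref{eq:comparable} holds with $c=1/6400$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
The hypothesis says that $\exc(\Omega)\leq\nu(\Omega)$. Hence $V(O)\leq\nu(O)$, and $X$ has bounded integral curvature by Theorem~\ref{thm:main}. Identify a relatively compact neighborhood of a given point with an isothermal chart $(D,d_\lambda)$. Applying the hypothesis to round discs gives \eqref{eq:disc-ineq} with $\Lambda=1$. Theorem~\ref{thm:analytic} then yields $\omega=-\Delta\log\lambda\leq\nu$ in this chart, and hence on $X$.
\end{proof}

\end{document}
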